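\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{condition}{Condition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\Asl{\mathop{\mathsf{Asl}}\nolimits}
\def\Cap{\mathop{\mathrm{Cap}}\nolimits}
\def\d{\mathrm d}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\one{\mathbf 1}

\begin{document}

\title[Aging for diffusions in random potentials]{Fractional kinetics and the arcsine law for diffusions in random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Aging, Langevin dynamics, random potential, fractional kinetics, time change}

\begin{abstract}
We prove that the Langevin diffusion in a smooth stationary random potential on $\R^d$, $d\ge2$, converges to the fractional kinetics process and ages according to the arcsine law, under conditions on the tail of the potential and on the capacity of one deep well. We verify these conditions for minus the square of a Gaussian field with finite range of dependence. For such fields this establishes the dynamical transition and the anomalous exponent predicted by Touya and Dean, and identifies the logarithmic corrections.
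\end{abstract}
\maketitle

\section{Introduction}

We show in this article that a Brownian particle in a smooth finite-dimensional energy landscape can age exactly as Bouchaud's trap model predicts. The setting is the following. Let $V\le0$ be a smooth stationary random function on $\R^d$, $d\ge2$. The Langevin dynamics at inverse temperature $\beta$ is
\begin{equation}\label{e:sde}
\d X_t=-\beta\nabla V(X_t)\,\d t+\sqrt2\,\d W_t,\qquad X_0=0.
\end{equation}
It is reversible with respect to $a(x)\d x$, where $a=e^{-\beta V}\ge1$. Let $Y$ be the accelerated diffusion with generator $\nabla\cdot a\nabla$, which is reversible with respect to the Lebesgue measure. Then $X$ is a time change of $Y$ by the inverse of the \emph{clock process} $S$:
\begin{equation}
S(s)=\int_0^s a(Y_u)\,\d u,\qquad X_t=Y_{S^{-1}(t)}.
\end{equation}

When $a(0)$ has a finite mean, the clock grows linearly and $X$ is diffusive; see \cite{DFGW89}, and \cite{CD16} for almost sure results under stronger moment assumptions. Our question is what happens when the mean is infinite. Touya and Dean \cite{TD07} studied it for $V=-\varphi^2/2$, with $\varphi$ a Gaussian field. They found that the diffusivity vanishes at a critical temperature. Relying on simulations and on an analogy with trap models, they predicted that below this temperature the mean square displacement grows with an exponent proportional to the temperature.

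We first recall what is rigorously known. Trap models were introduced in \cite{Bou92} as a caricature of such activated dynamics. Ben Arous and \v Cern\'y \cite{BC08} isolated the mechanism behind their aging. Shallow traps take little time, very deep traps are not found, and the remaining traps form a sparse cloud whose hitting is governed by potential theory. The clock therefore approaches a stable subordinator, and the arcsine law gives the two-time function. On $\mathbb Z^d$, $d\ge2$, aging and convergence to the fractional kinetics process were proved for independent traps in \cite{BCM06,BC07}. These results were extended to asymmetric trap dynamics and to independent heavy-tailed conductances in \cite{Mou11,BC11,Cer11,GS14}. More recently, aging was obtained for random hopping dynamics in the planar discrete Gaussian free field \cite{CLMS26}. For Langevin dynamics, \cite{ABK26} constructs an anomalous scaling limit in a log-correlated potential at weak disorder. We know of no earlier proof of a fractional kinetics limit, or of arcsine aging, for \eqref{e:sde} in a stationary potential in dimension $d\ge2$.

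We carry the scheme of \cite{BC08} over to this setting. The resulting approach has three features.

1. No traps are built into the dynamics. The depth of a well, the way out of it, and the medium between the wells are all determined by the same correlated function.

2. Neither coarse-graining nor quantitative homogenisation is needed, and the cases $d=2$ and $d\ge3$ are treated together. A comparison of resolvents shows that the clock is self-averaging, and this reduces its Laplace exponent to a computation for a single well.

3. Aging is proved at the microscopic level: the two-time function is the probability of finding the particle at the bottom of the same well at both times.

The application to squared Gaussian potentials is Theorem~\ref{t:gauss}. It shows that, for a field of unit variance, $X$ is diffusive for $\beta<1$, while for $\beta>1$ it ages and $|X_t|^2$ is of order $t^{1/\beta}$ times an explicit power of $\log t$.

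\medskip

We now make the statements precise. We write $\P$ for the law of $a$, $P_x$ for the law of the diffusions started at $x$ in a given landscape, and $\mathbf P=\E P_0$. The two-time function is
\begin{equation}
R_r(t,t';a)=P_0\big[\,|X_{t'}-X_t|\le r\big],\qquad r>0.
\end{equation}
Let $\Sigma_\alpha$, $\alpha\in(0,1]$, be the subordinator with $Ee^{-\lambda\Sigma_\alpha(s)}=e^{-s\lambda^\alpha}$. For $\alpha<1$ the arcsine law \cite{Ber96} states that $\Sigma_\alpha^{-1}(1)=\Sigma_\alpha^{-1}(1+\theta)$ with probability $\Asl_\alpha(1/(1+\theta))$, where
\begin{equation}
\Asl_\alpha(z)=\frac{\sin\alpha\pi}{\pi}\int_0^z u^{\alpha-1}(1-u)^{-\alpha}\,\d u .
\end{equation}

The conditions involve the observation time $t\to\infty$, a time scale $n=n(t)\to\infty$ for $Y$, and a depth scale $A=A(t)\to\infty$. We set $L=\log n$ if $d=2$ and $L=1$ if $d\ge3$. Let $Q=[0,1]^d$ and $Q_z=z+Q$. The first condition describes the randomness.

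\begin{condition}[\textbf A]
The field $a\ge1$ is smooth and stationary, and its restrictions to sets at distance at least $r_0$ are independent. Further, $\E\sup_Qa^\gamma<\infty$ for some $\gamma>0$.
\end{condition}

The second makes the shallow and the very deep wells negligible.

\begin{condition}[\textbf B]
There are $\alpha\in(0,1]$ and $C$ such that for all $b>0$
\begin{gather}
\limsup_{t\to\infty}\frac nt\,\E[a(0);\,a(0)\le bA]\le Cb^{1-\alpha},\label{e:B1}\\
\limsup_{t\to\infty}\frac nL\,\P\big[\sup\nolimits_Qa>bA\big]\le Cb^{-\alpha}.\label{e:B2}
\end{gather}
\end{condition}

The third concerns the time spent in one well. Let $B=B(0,r_0)$ be the open ball of radius $r_0$. For $K>0$ let $T=T_K$ be an independent exponential time of rate $\mu=K/n$, and put
\begin{equation}\label{e:v}
v(x)=E_x\exp\Big(-\frac\lambda t\int_0^{T}(a\one_B)(Y_s)\,\d s\Big).
\end{equation}

\begin{condition}[\textbf C]
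For all $\lambda,K>0$,
\begin{equation}
\lim_{b\to\infty}\limsup_{t\to\infty}\Big|\frac{\lambda n}t\,\E[a(0)v(0);\,a(0)\le bA]-\lambda^\alpha\Big|=0.
\end{equation}
\end{condition}

The last condition is needed only for the two-time function. It says that deep wells are narrow and isolated.

\begin{condition}[\textbf D]
For all $r,b>0$ there is $c>0$ such that, for large $t$ and all $z\in\mathbb Z^d$,
\begin{equation}
\P\big[\exists x\in Q,\ y\in Q_z:\ |x-y|>r,\ a(x)\wedge a(y)>bA\big]\le n^{-1-c}.
\end{equation}
\end{condition}

\begin{theorem}\label{t:main}
Assume (A)--(C). There is a deterministic matrix $\bar a\ge\mathrm{Id}$ with the following property. Let $\mathcal B$ be a Brownian motion with generator $\nabla\cdot\bar a\nabla$, independent of $\Sigma_\alpha$. Then, in $\P$-probability as $t\to\infty$:

(i) The finite-dimensional distributions of $\big(n^{-1/2}Y_{n\cdot},\,t^{-1}S(n\,\cdot)\big)$ under $P_0$ converge to those of $(\mathcal B,\Sigma_\alpha)$.

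(ii) The law of $n^{-1/2}X_{t\cdot}$ under $P_0$ converges weakly in $C([0,\infty),\R^d)$ to that of the fractional kinetics process $\mathcal B\circ\Sigma_\alpha^{-1}$.

(iii) If in addition $\alpha<1$ and (D) holds, then for all $r,\theta>0$
\begin{equation}\label{e:aging}
R_r(t,(1+\theta)t;a)\to\Asl_\alpha\big(1/(1+\theta)\big).
\end{equation}
\end{theorem}

\section{Landscape-independent mechanism of proof}

In this section we prove Theorem~\ref{t:main}. We interpret $e^{-\lambda S(s)/t}$ as the probability that $Y$ survives until time $s$ when it is killed at rate $\lambda a/t$. The aim is to show that the killing time divided by $n$ is asymptotically exponential. This plays the role of the condition on hitting times of Poisson clouds in \cite{BC08}. In analytic terms, the wells produce a constant absorption term, as in \cite{CM97}.

The parameter $K\ge1$ is kept fixed as $t\to\infty$ and is sent to infinity afterwards. The constants $C,c$ may depend on $\lambda$, but not on $t$, $K$ or $b$. Note that \eqref{e:B1} implies $n\le Ct$.

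\subsection{Potential theory for the accelerated diffusion}

Since $a$ need not be integrable, we work with the intrinsic metric, following Barlow and Deuschel \cite{BD10}. Let $D(x,y)$ be the infimum of $\int_\Gamma a^{-1/2}|\d x|$ over curves $\Gamma$ from $x$ to $y$. Then $D(x,y)\le|x-y|$, and $a|\nabla D(\cdot,E)|^2\le1$ a.e.\ for every set $E$.

\begin{lemma}\label{l:metric}
There is $c_0>0$ such that $\xi(x)=\sup_y\{c_0|x-y|-D(x,y)\}$ satisfies $\P[\sup_Q\xi>k]\le Ce^{-ck}$.
\end{lemma}

\begin{proof}
Call $z\in\mathbb Z^d$ open if $a\le a_0$ on $z+[-1,2]^d$. These events have a finite range of dependence, and their probability tends to one as $a_0\to\infty$. Fix $a_0$ large. By a union bound, with probability at least $1-Ce^{-k}$, every $*$-connected set of at least $k$ sites containing $0$ has at least half of its sites open.

A curve from $x\in Q$ to $y$ meets the cubes $Q_z$ of a $*$-connected set which contains $0$ and has at least $|x-y|/\sqrt d$ sites. If $|x-y|>3\sqrt d$, then for each such $z$ the curve has Euclidean length at least one inside $z+[-1,2]^d$. A point lies in at most $4^d$ of these larger cubes. Hence, on the above event, $D(x,y)\ge c_0|x-y|$ whenever $x\in Q$ and $|x-y|\ge Ck$.
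\end{proof}

The operator $\nabla\cdot a\nabla$ is the Laplacian of the weighted manifold $\R^d$ with the metric $D$ and the Lebesgue measure. By the lemma this manifold is complete, and the volume of its balls grows polynomially. So $Y$ does not explode \cite[Chapter~11]{Gri09}, and neither does $X$. The transition density $p_s$ of $Y$ is symmetric and positive. Hence the landscape seen from $Y_s$ is stationary and ergodic under $\mathbf P$.

Since $a\ge1$, the Nash inequality gives $p_s\le Cs^{-d/2}$. On any weighted manifold this bound implies \cite[Chapter~16]{Gri09}
\begin{equation}\label{e:gauss}
p_s(x,y)\le Cs^{-d/2}e^{-D(x,y)^2/5s},
\end{equation}
with $C$ depending only on $d$.

Let $G=\int_0^\infty e^{-\mu s}p_s\,\d s$ be the Green's function, and define
\begin{equation}
\mathcal E(f)=\int\big(a|\nabla f|^2+\mu f^2\big),\qquad \Cap(Q_z)=\inf\{\mathcal E(f):f\ge1\text{ on }Q_z\}.
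\end{equation}
The probability of hitting $Q_z$ before $T$ is $G\nu_z$, where the equilibrium measure $\nu_z$ is carried by $Q_z$ and has mass $\Cap(Q_z)$.

Put $\ell=\log^2n$ and $\mathcal G=\{\xi\le\ell^{3/4}\text{ on }B(0,3n)\}$. The probability of $\mathcal G^c$ decays faster than any power of $n$. Let $B_z=B(z,r_0+\sqrt d)$ and $N_z=\{x:D(x,B_z)\le1\}$. The set $N_z$ is determined by $a$ outside $B_z$, and $|N_z|\le C(1+\xi(z))^d$. Define
\begin{equation}
\kappa_z=1/L\quad(d=2),\qquad \kappa_z=|N_z|\,\one\{N_z\subset B(z,\ell)\}\quad(d\ge3).
\end{equation}
Then $\kappa_z$ is determined by $a$ on $B(z,\ell+1)$ and is independent of $a|_{Q_z}$. With $I_z(b)=\one\{\sup_{Q_z}a>bA\}$, \eqref{e:B2} gives, for large $t$,
\begin{equation}\label{e:kappa}
\E[\kappa_zI_z(b)]\le Cb^{-\alpha}/n.
\end{equation}
Finally, let $g(z)=\int_0^\infty e^{-\mu s}s^{-d/2}e^{-c|z|^2/s}\d s$, with $c$ small. Summing over $|z|\ge2\ell$,
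\begin{equation}\label{e:gsum}
\sum g(z)\le \frac{Cn}K,\qquad \sum g(z)^2\le\begin{cases}Cn,&d=2,\\ C\sqrt n,&d\ge3.\end{cases}
\end{equation}

A \emph{modification} of $a$ is a smooth function $a'\ge1$ which equals $a$ outside $B$.

\begin{lemma}\label{l:pot}
On $\mathcal G$, for large $t$, the following holds for $a$ and for all its modifications.

(a) $P_x[\sup_{u\le s}|Y_u-x|>r]\le Ce^{-cr^2/s}$ if $|x|\le n$ and $2\ell\le r\le n$.

(b) $G(x,y)\le Cg(z'-z)$ if $x\in Q_z$, $y\in Q_{z'}$, $|z|\le n$ and $|z-z'|\ge2\ell$.

(c) $\Cap(Q_z)\le C\kappa_z$ if $2\ell\le|z|\le n$. For $a$ itself this holds for all $|z|\le n$.
\end{lemma}

\begin{proof}
A modification decreases distances by at most $2r_0$: replace the part of a curve between its first and last visits to $\bar B$ by a segment. Thus $D(x,y)\ge c_0|x-y|/2$ whenever $|x|\le2n$ and $|x-y|\ge\ell$. With \eqref{e:gauss} this gives (b). It also gives $P_y[|Y_u-y|\ge r/2]\le Ce^{-cr^2/s}$ for $u\le s$ and $|y|\le2n$. The strong Markov property at the exit time from $B(x,r)$ then yields (a).

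For (c) in $d\ge3$, use the test function $(1-D(\cdot,B_z))_+$. Its energy is at most $2|N_z|$, and on $\mathcal G$ its support lies in $B(z,\ell)$.

For $d=2$, take $\log(n^{1/4}/D(z,\cdot))/\log(n^{1/4}/\ell)$, truncated to $[0,1]$. The set $\{D(z,\cdot)\le r\}$ has area at most $Cr^2$ for $r\ge\ell$. Summing over dyadic values of $r$, the energy is at most $C/\log n+C\mu\sqrt n$.
\end{proof}

The next lemma uses only Condition (A).

\begin{lemma}\label{l:ip}
There is a matrix $\bar a\ge\mathrm{Id}$ such that, for a.e.\ $a$, the process $n^{-1/2}Y_{n\cdot}$ converges in law under $P_0$ to $\mathcal B$.
\end{lemma}

\begin{proof}
We use the classical corrector construction \cite{JKO94}. Since the identity map may have infinite energy, we first replace it by
\begin{equation}
\Psi(x)=\int y\,(1-D(x,y))_+\,\d y\Big/\int(1-D(x,y))_+\,\d y .
\end{equation}
The denominator is bounded below, because $D(x,y)\le|x-y|$. Hence the stationary fields $|\Psi(x)-x|$ and $\sqrt a\,|\nabla\Psi|$ are bounded by $C(1+\xi)^{d+1}$. In particular $\E\nabla\Psi=\mathrm{Id}$ and $\E[a|\nabla\Psi|^2]<\infty$.

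Let $\mathcal H$ be the closure in $L^2(a(0)\P)$ of the gradients of bounded stationary fields of finite energy. The projection of $\nabla\Psi_i$ on $\mathcal H^\perp$ is the gradient of a function $\Theta_i$. Since $a\ge1$, we have $\nabla\Theta_i\in L^2(\P)$ and $\E\nabla\Theta_i=e_i$. So $\bar a_{ij}=\E[a\nabla\Theta_i\cdot\nabla\Theta_j]$ satisfies $\bar a\ge\mathrm{Id}$.

The space $\mathcal H$ contains the gradients of the fields $\zeta*f$, where $\zeta\in C_c^\infty$ and $f$ is a bounded stationary field which vanishes at $x$ unless $a$ is bounded by a given constant on $x+\operatorname{supp}\zeta$. Orthogonality to these gives $\nabla\cdot a\nabla\Theta_i=0$. Thus $\Theta(Y)$ is a continuous local martingale. By the ergodic theorem its bracket at time $s$ is $2s\bar a+o(s)$. So the claim holds for $\Theta(Y)-\Theta(0)$.

The function $\chi(x)=\Theta(x)-x$ has a stationary, centred, square integrable gradient. Therefore $R^{-1}\chi(R\,\cdot)\to0$ in $L^2_{\rm loc}$, a.s. By the Borel--Cantelli lemma, $\mathcal G$ holds for all large $n$, so Lemma~\ref{l:pot}(a) gives tightness of $n^{-1/2}Y_{n\cdot}$. Together with $p_s\le Cs^{-d/2}$, this shows that $n^{-1/2}\chi(Y_{ns})\to0$ in probability for every $s>0$, which identifies the limit.
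\end{proof}

\subsection{Convergence of the clock process}

Fix $\lambda>0$, and set
\begin{equation}
F_K(x)=E_xe^{-\lambda S(T_K)/t},\qquad w=1-F_K.
\end{equation}
We first show that a particle starting in one well is unlikely to be killed by the others. We will use that, by $p_s\le Cs^{-d/2}$, the expected time spent in $B(0,3\ell)$ before $T$ is at most $C\ell^2\log n$ in any landscape $a\ge1$.

\begin{lemma}\label{l:far}
There are events $\mathcal G'$, determined by $a$ outside $B$, such that $\P[\mathcal G']\to1$ and on $\mathcal G'$
\begin{equation}\label{e:far}
E_0\Big[1-\exp\Big(-\frac\lambda t\int_0^T(a\one_{B^c})(Y_s)\,\d s\Big)\Big]\le\frac CK .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal G'$ be the event that \eqref{e:far} holds for all modifications of $a$. It depends only on $a$ outside $B$. By (A), with probability tending to one, $\mathcal G$ holds and $a\le\sqrt n$ on $B(0,3\ell)$. In that case, for any modification, the killing in $B(0,3\ell)\setminus B$ contributes $o(1)$. So does the event that $Y$ leaves $B(0,n/2)$ before $T$.

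The probability of being killed in $Q_z$ is bounded both by the hitting probability of $Q_z$ and by $(\lambda/t)\int_{Q_z}G(0,y)a(y)\d y$. By Lemma~\ref{l:pot}, the remaining contribution is therefore at most a constant times
\begin{equation}
\sum_{2\ell\le|z|\le n}g(z)c_z,\qquad c_z=\kappa_z\wedge\frac\lambda t\int_{Q_z}a .
\end{equation}
We have $c_z\le\kappa_zI_z(1)+(\lambda/t)\int_{Q_z}a\one\{a\le A\}$. Hence $\E c_z\le C/n$ by \eqref{e:B1} and \eqref{e:kappa}, and the sum has mean at most $C/K$.

Its variance tends to zero, by \eqref{e:gsum}. Indeed, if $d=2$, the $c_z$ have a bounded range of dependence and $c_z\le1/L$, so the variance is $O(1/L)$. If $d\ge3$, the range is $O(\ell)$ and $c_z\le C\ell^d$, so the variance is $O(\ell^{2d}n^{-1/2})$.
\end{proof}

\begin{lemma}\label{l:mom}
We have $\limsup_{t\to\infty}\E w(0)^2\le CK^{-2}$, and
\begin{equation}
\lim_{K\to\infty}\limsup_{t\to\infty}\big|K\,\E w(0)-\lambda^\alpha\big|=0.
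\end{equation}
\end{lemma}

\begin{proof}
The probability of being killed in $B$ before $T$ is at most $Ct^{-1}\ell^2\log n\,\sup_Ba$, which tends to zero in $\P$-probability. The first claim thus follows from Lemma~\ref{l:far}.

For the second, differentiate $\exp(-\frac\lambda t\int_s^Ta(Y_u)\d u)$ in $s$. This gives $w=G(\lambda aF_K/t)$, and by stationarity
\begin{equation}\label{e:mean}
K\,\E w(0)=\frac{\lambda n}t\,\E[a(0)F_K(0)].
\end{equation}
On $\mathcal G'$ we have $0\le v(0)-F_K(0)\le C/K$, and $\mathcal G'$ is independent of $a(0)$. By \eqref{e:B1}, replacing $F_K$ by $v$ on $\{a(0)\le bA\}$ changes \eqref{e:mean} by at most $Cb^{1-\alpha}/K+o(1)$.

It remains to treat the very deep wells. Let $v^Q\ge F_K$ be defined as in \eqref{e:v}, with $Q$ in place of $B$. The measure $\nu=(\lambda/t)av^Q\one_Q\d x$ satisfies $G\nu=1-v^Q\le1$. Hence $\nu(Q)=\int G\nu_0\,\d\nu=\int G\nu\,\d\nu_0\le\Cap(Q)$. Averaging over $Q$,
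\begin{equation}
\frac{\lambda n}t\,\E[a(0)F_K(0);\,a(0)>bA]\le n\,\E[\Cap(Q)I_0(b)]\le Cb^{-\alpha}+o(1).
\end{equation}
Here we used Lemma~\ref{l:pot}(c) and \eqref{e:kappa} on $\mathcal G$, and $\Cap(Q)\le2|N_0|$ on $\mathcal G^c$. We now apply (C), letting $t\to\infty$, then $K\to\infty$, and then $b\to\infty$.
\end{proof}

The next proposition is the central step. The idea of obtaining independent increments from self-averaging, and the comparison with the resolvent of the Laplacian, go back to Mourrat \cite{Mou11}.

\begin{proposition}\label{p:clock}
For all $\lambda,u>0$, $E_0e^{-\lambda S(un)/t}\to e^{-u\lambda^\alpha}$ in $\P$-probability.
\end{proposition}

\begin{proof}
For $s>0$ let $U_s=(s-n\nabla\cdot a\nabla+n\lambda a/t)^{-1}$, so that $F_s=sU_s1$. The resolvent identity $U_s-U_K=(K-s)U_sU_K$, applied to the function $1$, gives $F_s=F_K-(K-s)U_sw$. Put $\bar w=\E w(0)$ and $f=w-\bar w$. Then
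\begin{equation}\label{e:res}
F_s\Big(1+\frac{(K-s)\bar w}s\Big)=1-w-(K-s)U_sf.
\end{equation}
We show that the last term is small.

Since $a\ge1$, we have $U_s^2\le s^{-1}U_s\le s^{-1}(s-n\Delta)^{-1}$ as operators on $L^2(\R^d)$. Apply this to $f\one_{B(0,R)}$, take expectations, divide by the volume, and let $R\to\infty$. As $f$ is bounded and $sU_s$ is a stationary sub-Markov kernel, we obtain
\begin{equation}\label{e:var}
\E[U_sf(0)^2]\le s^{-2}\int\mathrm{Cov}\big(w(0),w(x)\big)\,k(x)\,\d x.
\end{equation}
Here $k$ is the kernel of $s(s-n\Delta)^{-1}$, a fixed probability density dilated by $\sqrt n$.

Let $r=\sqrt nK^{-1/4}$. The $k$-measure of $B(0,3r)$ does not depend on $n$, and tends to zero as $K\to\infty$. On this ball the covariance is at most $CK^{-2}+o(1)$, by Lemma~\ref{l:mom}.

For $|x|\ge3r$, stop $Y$ when it has moved a distance $r$. On $\mathcal G$ this changes $w(0)$ by at most $Ce^{-cr\sqrt\mu}=Ce^{-cK^{1/4}}$, by Lemma~\ref{l:pot}(a). The stopped versions of $w(0)$ and $w(x)$ are independent. So the covariance is at most $Ce^{-cK^{1/4}}+o(1)$. Altogether,
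\begin{equation}
\lim_{K\to\infty}\limsup_{t\to\infty}K^2\,\E[U_sf(0)^2]=0 .
\end{equation}

By \eqref{e:res} and Lemma~\ref{l:mom}, $F_s(0)\to s/(s+\lambda^\alpha)$ in $L^2(\P)$ for every $s>0$. Now $F_s(0)/s$ is the Laplace transform of the monotone function $u\mapsto E_0e^{-\lambda S(un)/t}$. The claim follows from the continuity theorem, applied along almost surely convergent subsequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(i), (ii)]
Fix $\zeta\in\R^d$ and $\lambda\ge0$. For $\delta>0$ let $Z_1=\exp(i\zeta\cdot Y_{\delta n}/\sqrt n)$ and $Z_2=\exp(-\lambda S(\delta n)/t)$. By Lemma~\ref{l:ip} and Proposition~\ref{p:clock},
\begin{equation}
\limsup_{t\to\infty}\mathbf E|Z_1-1|^4\le C\delta^2,\qquad\limsup_{t\to\infty}\mathbf E|Z_2-1|^{4/3}\le C\delta.
\end{equation}
Write $Z_1Z_2=Z_1+Z_2-1+(Z_1-1)(Z_2-1)$. The same two results and H\"older's inequality give
\begin{equation}
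\limsup_{t\to\infty}\E\big|E_0[Z_1Z_2]-e^{-\delta(\zeta\cdot\bar a\zeta+\lambda^\alpha)}\big|\le C\delta^{5/4}.
\end{equation}
A joint Fourier--Laplace transform of increments is a product of $O(1/\delta)$ such factors. Remove them one at a time, starting from the last, using the Markov property and the stationarity of the landscape seen from $Y$. The total error in $L^1(\P)$ is $O(\delta^{1/4})+o(1)$. This proves (i).

The process $\Sigma_\alpha$ is strictly increasing and unbounded, so its inverse is continuous. By (i) and monotonicity, $n^{-1}S^{-1}(t\,\cdot)$ converges in law to $\Sigma_\alpha^{-1}$ for the locally uniform topology. By Lemma~\ref{l:ip} the convergence holds jointly with that of $n^{-1/2}Y_{n\cdot}$. Composition gives (ii).
\end{proof}

\subsection{From the clock process to aging}

To deduce \eqref{e:aging} we need two more facts, which replace the post-processing conditions of \cite{BC08}. Let $\mathcal D=\{x:a(x)>bA\}$ be the set of deep points. The first fact is that the particle lies in $\mathcal D$ at a prescribed time.

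\begin{lemma}\label{l:deep}
For $t'=t'(t)\ge t$,
\begin{equation}
\limsup_{t\to\infty}\mathbf E\big[e^{-S^{-1}(t')/n};\,X_{t'}\notin\mathcal D\big]\le Cb^{(1-\alpha)/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Pi_sf(x)=E_x[e^{-S^{-1}(s)/n}f(X_s)]$. This is the semigroup of $X$ killed at rate $1/(na)$, and it is symmetric with respect to $a(x)\d x$. On stationary fields it therefore acts by self-adjoint contractions of $L^2(a(0)\P)$.

Take $f=1/a$ in this space. The function $s\mapsto\langle f,\Pi_sf\rangle=\|\Pi_{s/2}f\|^2$ is non-increasing. The substitution $s=S(u)$ gives
\begin{equation}
\int_0^\infty\langle f,\Pi_sf\rangle\,\d s=\mathbf E\int_0^\infty e^{-S^{-1}(s)/n}\frac{\d s}{a(X_s)}=n.
\end{equation}
Hence $\|\Pi_{t'}f\|^2\le n/2t$. The expectation in the lemma equals $\langle\Pi_{t'}f,\one_{\mathcal D^c}\rangle$, and $\|\one_{\mathcal D^c}\|^2=\E[a(0);a(0)\le bA]$. We conclude by the Cauchy--Schwarz inequality and \eqref{e:B1}.
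\end{proof}

The second fact is that a short piece of the trajectory of $Y$ meets only one deep well.

\begin{lemma}\label{l:two}
Assume (D). Let $\mathcal T$ be the event that, before time $n/K$, $Y$ visits two points of $\mathcal D$ at distance larger than $r$. Then $\limsup_{t\to\infty}\mathbf P[\mathcal T]\le Cb^{-2\alpha}K^{-2}$.
\end{lemma}

\begin{proof}
Since $T>n/K$ with probability $e^{-1}$, we may replace $n/K$ by $T$. Up to an error $o(1)$ we may assume that $\mathcal G$ holds, that $\mathcal D$ misses $B(0,3\ell)$, and that $Y$ stays in $B(0,n/2)$. Let the two points lie in $Q_z$ and $Q_{z'}$, in the order of their visits. By Lemma~\ref{l:pot}, $Q_z$ is hit with probability at most $Cg(z)\kappa_z$.

By (D) and \eqref{e:gsum}, the pairs with $|z-z'|\le3\ell$ contribute at most $Cn\ell^{2d}n^{-1-c}=o(1)$. For the other pairs, the strong Markov property gives the bound
\begin{equation}
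C\sum_{z,z'}g(z)g(z'-z)\,\E\big[\kappa_zI_z(b)\,\kappa_{z'}I_{z'}(b)\big].
\end{equation}
The expectation factorises, and \eqref{e:kappa} and \eqref{e:gsum} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}(iii)]
Let $t'=(1+\theta)t$. Almost surely, $\mathcal B\circ\Sigma_\alpha^{-1}$ takes the same value at times $1$ and $1+\theta$ if and only if $\Sigma_\alpha^{-1}$ does. So the upper bound in \eqref{e:aging} follows from (ii) and the arcsine law.

For the lower bound fix $\varepsilon>0$. Choose $M$ so that $\mathbf P[S^{-1}(t')>Mn]\le\varepsilon$ for large $t$. By Lemma~\ref{l:deep}, we can then choose $b$ so small that $X_t,X_{t'}\in\mathcal D$ with $\mathbf P$-probability at least $1-2\varepsilon$.

Cover $[0,Mn]$ by $O(MK)$ intervals of length $n/K$, consecutive ones overlapping by half. By stationarity and Lemma~\ref{l:two}, for $K$ large, the probability that $Y$ visits two points of $\mathcal D$ at distance larger than $r$ during one of these intervals is at most $\varepsilon$.

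Thus, outside an event of $\mathbf P$-probability $4\varepsilon$, the inequality $S^{-1}(t')-S^{-1}(t)<n/2K$ implies $|X_{t'}-X_t|\le r$. By the convergence of the inverse clock, the $P_0$-probability of this inequality is at least $\Asl_\alpha(1/(1+\theta))-o(1)$, in $\P$-probability. As $\varepsilon$ is arbitrary, Markov's inequality completes the proof.
\end{proof}

\section{Aging in a squared Gaussian potential}

Let $q\in C_c^\infty(B(0,r_0/2))$ satisfy $\int q^2=1$. Let $\varphi=(\varphi^1,\dots,\varphi^m)$, $m\ge1$, consist of independent convolutions of $q$ with white noise. Their covariance $\rho(x)=\int q(y)q(x+y)\d y$ is supported in $B$. It satisfies $\rho(0)=1$ and $|\rho(x)|<1$ for $x\ne0$, and the matrix $\Lambda=-\nabla^2\rho(0)$ is positive definite. We take
\begin{equation}
V=-|\varphi|^2/2,\qquad a=e^{\beta|\varphi|^2/2}.
\end{equation}
The case $m=1$ is the potential of \cite{TD07}. For $m=2$, $-V$ is the intensity of a complex Gaussian wave, the usual model of an optical speckle.

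We first explain why a transition should occur. The deep wells are the high peaks of $|\varphi|$. Peaks higher than $h$ have density of order $h^{d+m-2}e^{-h^2/2}$. A peak of height $h$ has width of order $1/h$, so its mass under $a(x)\d x$ is of order $h^{-d}e^{\beta h^2/2}$. The masses therefore have a power tail of index $1/\beta$, up to logarithms.

\begin{theorem}\label{t:gauss}
Let $d\ge2$, $m\ge1$, and let $\mathcal B$ be as in Lemma~\ref{l:ip}.

(i) If $\beta<1$, then for a.e.\ $\varphi$ the process $t^{-1/2}X_{t\cdot}$ converges in law to $(1-\beta)^{m/4}\mathcal B$.

(ii) If $\beta=1$, the law of $n^{-1/2}X_{t\cdot}$ converges in $\P$-probability to that of $\mathcal B$, for $n=c_*t(\log t)^{-m/2}$ and some $c_*\in(0,\infty)$.

(iii) If $\beta>1$, put $\alpha=1/\beta$ and
\begin{equation}\label{e:n}
n=c_*\,t^\alpha(\log t)^\eta,\qquad
\eta=\begin{cases}1-m/2,&d=2,\\ 1-m/2-(1-\alpha)d/2,&d\ge3.\end{cases}
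\end{equation}
For some $c_*\in(0,\infty)$, the law of $n^{-1/2}X_{t\cdot}$ converges in $\P$-probability to that of $\mathcal B\circ\Sigma_\alpha^{-1}$. Moreover, for all $r,\theta>0$, in $\P$-probability,
\begin{equation}
\lim_{t\to\infty}P_0\big[\,|X_{(1+\theta)t}-X_t|\le r\big]=\Asl_{1/\beta}\big(1/(1+\theta)\big).
\end{equation}
\end{theorem}

\begin{remark}
1. The exponent $1/\beta$ is the one predicted in \cite{TD07}. The logarithmic correction vanishes in the planar case with $m=2$.

2. The proof uses the finite range of $\rho$ and the upper bound on $V$, and we make no claim without them. In (ii) and (iii) we obtain convergence in probability with respect to the landscape. We have not proved almost sure convergence, which is known for the lattice models with independent disorder \cite{BC07,BC11,Cer11}.
\end{remark}

\subsection{Potential theory of a single well}

In this subsection $\beta>1$, and $n$ is given by \eqref{e:n} with an arbitrary $c_*$. Set
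\begin{equation}\label{e:A}
A=2t\quad(d=2),\qquad A=t(2\alpha\log t)^{d/2}\quad(d\ge3).
\end{equation}
The field $\psi=\varphi-\rho\,\varphi(0)$ is independent of $\varphi(0)$. It vanishes at $0$ and equals $\varphi$ outside $B$. Fix $y>0$, and define $h=h(t)$ by $e^{\beta h^2/2}=yA$. By rotational symmetry in $\R^m$, the law of $a$ given $a(0)=yA$ is that of
\begin{equation}
a_h=\exp\big(\beta|h\rho e_1+\psi|^2/2\big).
\end{equation}
Note that $a_h$ is a modification of $a$, and that $LA/(th^d)\to1$.

\begin{proposition}\label{p:well}
There are functions $M_*$ and $\mathfrak c$ of $\psi$, with values in $(0,\infty)$ and with $\E[\mathfrak c/M_*]<\infty$, such that for all $y,\lambda,K>0$ the function \eqref{e:v} in the landscape $a_h$ satisfies
\begin{equation}
\lim_{t\to\infty}v(0)=\frac{\mathfrak c}{\mathfrak c+\lambda yM_*}\qquad\text{a.s.}
\end{equation}
\end{proposition}

Here $M_*$ and $\mathfrak c$ are the rescaled mass and the rescaled capacity of the well. We begin with the mass. Locally uniformly in $x$,
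\begin{equation}\label{e:shape}
\frac{a_h(x/h)}{a_h(0)}\to\exp\Big(-\frac\beta2\,x\cdot\Lambda x+\beta\,x\cdot\nabla\psi^1(0)\Big).
\end{equation}
Let $M_*$ be the integral of the right-hand side. It is bounded below by a deterministic positive constant. On $B$ we have $1-\rho(x)^2\ge c|x|^2$ and $|\psi(x)|\le C_\psi|x|$, so dominated convergence gives
\begin{equation}\label{e:mass}
\lim_{t\to\infty}\frac Lt\int_Ba_h=\lim_{R\to\infty}\lim_{t\to\infty}\frac Lt\int_{B(0,R/h)}a_h=yM_* .
\end{equation}

For the capacity, fix a ball $B'$ centred at $0$ on which $\rho\ge1/2$. Write $\bar f$ for the average of $f$ over $B'$. In the landscape $a_h$ define
\begin{equation}
\mathcal C^-=\inf\{\mathcal E(f):\bar f=1\}\ \le\ \mathcal C^+=\inf\{\mathcal E(f):f=1\text{ on }B'\}.
\end{equation}

\begin{lemma}\label{l:cap}
Almost surely, $L\mathcal C^-$ and $L\mathcal C^+$ converge to the same limit $\mathfrak c>0$, which is integrable and does not depend on $y$ or $K$.
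\end{lemma}

\begin{proof}
The function $\delta(x)=D(x,B)$ does not depend on the landscape inside $B$. By Lemma~\ref{l:metric} it satisfies $3+\delta(x)\ge c'(3+|x|)$ for a random $c'>0$.

\emph{The case $d\ge3$.} Let $O=\{\rho\ne0\}\subset B$. Outside $O$ the field $a_h$ does not depend on $h$, while $a_h\to\infty$ locally uniformly in $O$. Let $\mathfrak c$ be the infimum of $\int_{O^c}a_h|\nabla f|^2$ over compactly supported $f\in H^1$ with $\nabla f=0$ a.e.\ on $O$ and $f=1$ on $B'$. Then $0<\mathfrak c\le|N_0|$. Since $\mu\to0$, we have $\limsup\mathcal C^+\le\mathfrak c$.

Conversely, the minimisers for $\mathcal C^-$ are bounded in $L^{2d/(d-2)}$, and their gradients are bounded in $L^2$. Take a weak limit $f$ along a sequence realising $\liminf\mathcal C^-$. It satisfies $\nabla f=0$ on $O$, $f=1$ on $B'$, and $\int_{O^c}a_h|\nabla f|^2\le\liminf\mathcal C^-$. Multiply $f$ by $\chi=(1-J^{-1}\log(1+\delta))_+$, which has compact support and equals one on $B$. By Hardy's inequality,
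\[
\int a_hf^2|\nabla\chi|^2\le C'J^{-2}\int\frac{f^2}{|x|^2}\xrightarrow{J\to\infty}0 .
\]
Hence $\mathfrak c\le\liminf\mathcal C^-$.

\emph{The case $d=2$.} We first show that the landscape inside $B$ is irrelevant. We have $\mathcal C^+\le\mathcal C^*:=\inf\{\mathcal E(f):f=1\text{ on }B\}$, and $\mathcal C^*$ is the same for all modifications of $a$. Given $f$ with $\bar f=1$, put
\[
\tilde f=1+(f-1)\chi,\qquad \chi=1\wedge J^{-1}\big(\log\log(3+\delta)-\log\log3\big).
\]
Then $\tilde f=1$ on $B$, and $\tilde f=f$ outside a bounded set. The planar Hardy inequality reads
\begin{equation}
\int\frac{(f-\bar f)^2}{(3+|x|)^2\log^2(3+|x|)}\le C\int|\nabla f|^2 .
\end{equation}
It gives $\int a_h(f-1)^2|\nabla\chi|^2\le C'J^{-2}\mathcal E(f)$, and hence $\mathcal E(\tilde f)\le(1+C'/J)\mathcal E(f)+C'_J\mu$. Comparison with the Laplacian gives $\mathcal C^-\ge c/L$, which is much larger than $\mu$. Therefore $\mathcal C^*/\mathcal C^-\to1$, uniformly over all modifications of $a$. It thus suffices to compute $\mathcal C^-$ for $a$ itself.

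Let $f_s$ be the density of $Y_s$ when $Y_0$ is uniform on $B'$. By duality,
\begin{equation}
1/\mathcal C^-=\int_0^\infty e^{-\mu s}\|f_{s/2}\|_2^2\,\d s .
\end{equation}
The probability densities $sf_s(\sqrt s\,\cdot)$ are uniformly bounded. They are also bounded in $H^1$, because $\int a|\nabla f_s|^2\le s^{-1}\|f_{s/2}\|_2^2\le Cs^{-2}$. By Lemma~\ref{l:ip}, which by stationarity holds for a.e.\ starting point, they converge weakly to the density of $\mathcal B(1)$. By Rellich's theorem and tightness they converge in $L^2$. So $s\|f_{s/2}\|_2^2\to(4\pi\sqrt{\det\bar a})^{-1}$, and the lemma holds with $\mathfrak c=4\pi\sqrt{\det\bar a}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:well}]
The function $u=1-v$ takes values in $[0,1]$ and solves $\mu u-\nabla\cdot a_h\nabla u=(\lambda/t)a_h\one_B(1-u)$. It is the minimiser of
\begin{equation}
\mathcal J(f)=\mathcal E(f)+\frac\lambda t\int_Ba_h(1-f)^2 .
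\end{equation}
Put $j(\sigma)=\mathfrak c\sigma^2+\lambda yM_*(1-\sigma)^2$. Test $\mathcal J$ with $\sigma$ times the minimiser for $\mathcal C^+$, where $\sigma\in[0,1]$. By \eqref{e:mass} and Lemma~\ref{l:cap}, this gives $\limsup L\mathcal J(u)\le\min j$.

We next show that $u$ is nearly constant where the mass lies. On $B'$ we have $a_h\ge e^{ch^2}$ for large $h$. The Poincar\'e inequality therefore gives $\int_{B'}(u-\bar u)^2=O(e^{-ch^2})$. The bounded function $u(\cdot/h)$ solves an equation with principal part $\Delta$, whose drift and right-hand side are bounded on compact sets, uniformly in $h$. By interior estimates these functions are locally equi-Lipschitz. Hence $\sup_{B(0,R/h)}|u-\bar u|\to0$ for every $R$.

Let $\sigma$ be a limit point of $\bar u$. Since $\mathcal E(u)\ge\bar u^2\mathcal C^-$, Lemma~\ref{l:cap} and \eqref{e:mass} give $j(\sigma)\le\limsup L\mathcal J(u)\le\min j$. So $\sigma=\lambda yM_*/(\mathfrak c+\lambda yM_*)$, and $u(0)$ converges to this value.
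\end{proof}

\subsection{Proof of Theorem~\ref{t:gauss}}

We use two Gaussian estimates. The law of $a(0)$ has density $c_1(\log x)^{m/2-1}x^{-1-1/\beta}$ on $(1,\infty)$. Further,
\begin{equation}\label{e:sup}
\P\big[\sup\nolimits_Q|\varphi|>h\big]\le Ch^{d+m-2}e^{-h^2/2},\qquad h\ge1.
\end{equation}
Indeed, by \cite[Theorem~2.4]{Tal94}, a centred Gaussian process of unit variance whose covering numbers are $O(\varepsilon^{-k})$ exceeds $h$ with probability $O(h^{k-1}e^{-h^2/2})$. We apply this to $e\cdot\varphi(x)$ on $Q\times\mathbb S^{m-1}$, with $k=d+m-1$.

Condition (A) follows for every $\beta$. If $\beta<1$, the ergodic theorem gives $S(s)/s\to\E a(0)=(1-\beta)^{-m/2}$ a.s., and (i) follows from Lemma~\ref{l:ip}. We now verify the remaining conditions for $\beta>1$, with the scales \eqref{e:n} and \eqref{e:A}.

\emph{Condition} (B). These scales satisfy $(n/t)A^{1-\alpha}(\log A)^{m/2-1}\to c_2c_*$ for a constant $c_2>0$. Consider the image of the measure $(n/t)a(0)\,\d\P$ under $y=a(0)/A$. By the formula for the density, on every interval $(0,b]$ it converges in total variation to $c_1c_2c_*\,y^{-\alpha}\d y$. This gives \eqref{e:B1}.

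By \eqref{e:sup}, the quantity in \eqref{e:B2} is at most $C(n/L)(\log t)^{(d+m-2)/2}(bA)^{-\alpha}$ for large $t$. The choice of $\eta$ makes this $O(b^{-\alpha})$.

\emph{Condition} (C). By Proposition~\ref{p:well} and bounded convergence,
\begin{equation}
\lim_{t\to\infty}\frac{\lambda n}t\,\E[a(0)v(0);\,a(0)\le bA]
=c_1c_2c_*\,\E\int_0^b\frac{\lambda\mathfrak c\,y^{-\alpha}}{\mathfrak c+\lambda yM_*}\,\d y .
\end{equation}
As $b\to\infty$, the right-hand side tends to
\begin{equation}
c_1c_2c_*\,\frac{\pi}{\sin\alpha\pi}\,\E\big[(\mathfrak c/M_*)^{1-\alpha}\big]\,\lambda^\alpha .
\end{equation}
The expectation is positive and finite. We choose $c_*$ so that the coefficient of $\lambda^\alpha$ equals one.

\emph{Condition} (D). Let $\rho_r=\sup_{|x|\ge r}|\rho(x)|<1$, and define $h$ by $e^{\beta h^2/2}=bA$, so that $h^2\sim2\log n$. On the event in (D), $e\cdot\varphi(x)+e'\cdot\varphi(y)>2h$ for some unit vectors $e,e'$ and some $x\in Q$, $y\in Q_z$ with $|x-y|>r$. This Gaussian process has variance at most $2+2\rho_r$, and its expected supremum is bounded uniformly in $z$. By the Borell--TIS inequality \cite[Theorem~2.1.1]{AT07}, the event has probability at most
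\[
\exp\Big(-\frac{(2h-C)^2}{4+4\rho_r}\Big)=n^{-2/(1+\rho_r)+o(1)} .
\]
So (D) holds, and Theorem~\ref{t:main} gives (iii).

\emph{The case $\beta=1$.} Take $\alpha=1$ and $A=t(\log t)^{d+m}$. Choose $c_*$ so that $(n/t)\E[a(0);a(0)\le bA]\to1$ for all $b$. Together with \eqref{e:sup}, this gives (B).

Under the measure $(n/t)a(0)\one\{a(0)\le bA\}\d\P$, the variable $|\varphi(0)|$ has density proportional to $h^{m-1}$ on $[0,(1+o(1))\sqrt{2\log t}]$, and it is independent of $\psi$. Hence $\sup_Ba\le t^{1-\varepsilon}$ outside a set of measure $O(\varepsilon)+o(1)$. Where this bound holds, $1-v(0)\le Ct^{-\varepsilon}\ell^2\log n\to0$. This proves (C), and (ii) follows from Theorem~\ref{t:main}(ii). \qed

\end{document}
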